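\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\wh}{\widehat}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Gys}{Gys}
\DeclareMathOperator{\ad}{ad}
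\DeclareMathOperator{\mm}{m}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{The reciprocity law for restriction to the derived subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G_1\subset\G_2$ be reductive $p$-adic groups with the same derived group. Adler and Prasad conjectured that multiplicities upon restriction from $\G_2$ to $\G_1$ are computed by the component groups of Langlands parameters. We prove an unconditional form of this law, for all groups and all $p$, in which the component groups are replaced by groups that we construct from Hecke operators. We deduce that the local Langlands correspondence for either one of the two groups implies the correspondence for the other, together with the conjectured formula.
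\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a finite extension of $\Q_p$, and let $\G_1\subset\G_2$ be connected reductive $k$-groups with the same derived group. An irreducible representation $\pi_2$ of $\G_2(k)$ restricts to a finite direct sum of irreducible representations $\pi_1$ of $\G_1(k)$, with multiplicities $\mm(\pi_2,\pi_1)$. Adler and Prasad \cite{AP} conjectured that $\mm(\pi_2,\pi_1)$ equals a multiplicity upon restriction in the opposite direction, between the component groups of the Langlands parameters. Their conjecture presupposes the local Langlands correspondence for both groups. They suggest that one might instead use it to carry the correspondence from one group to the other.

The formula is known in several situations where both correspondences are explicit: for inner forms of $\mathrm{GL}_n$ \cite{HS}, for unipotent and principal series representations \cite{Sol}, and for Kaletha's supercuspidal packets \cite{BM}. Choiy \cite{Ch} and Xu \cite{Xu} obtain versions of it from working hypotheses on both groups, or on twisted endoscopy.

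In this paper, we treat arbitrary groups and arbitrary $p$. We attach to each tempered parameter $\varphi$ a set $\Pi_\varphi$ of representations, using the semisimple correspondence of Fargues and Scholze \cite{FS}. To each member of $\Pi_\varphi$ we attach a projective representation of a subgroup of the centralizer of $\varphi$. These enhancements always obey the reciprocity law (Theorem \ref{thm:recip}). If $\Pi_\varphi$ has the expected stable character and $R$-groups for \emph{one} of the two groups, then the same is true for the other, the enhancements are ordinary representations of the full component groups, and the formula of Adler and Prasad holds (Theorem \ref{thm:main}).

We do not prove the local Langlands conjecture itself. We do not show that the sets $\Pi_\varphi$ are nonempty or that they exhaust the tempered dual, and without a hypothesis we do not show that our subgroups are as large as expected. Our labelling of a packet is defined by Hecke operators, and we do not compare it with the labelling defined by endoscopic character identities.

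When $\varphi$ is supercuspidal, the representations of its centralizer act on $\Pi_\varphi$ \cite[\S X.2]{FS}. Fu \cite{Fu} and Kazhdan--Varshavsky \cite{KV} used this action to prove stability and an endoscopic decomposition. For other discrete parameters, Hecke operators do not preserve the discrete series, and the centralizer that acts is that of the semisimplified parameter, which is too large. Most of our work goes into these two difficulties.

After stating the theorems (\S\ref{sec:thms}) and recalling what we need about $\Bun_\G$ (\S\ref{sec:bun}), we show that Hecke operators do act on the discrete series once certain standard sheaves are discarded (\S\ref{sec:window}). The construction is modelled on weighted cohomology \cite{GHM} and on window categories \cite{HL}; related decompositions on the spectral side are in \cite{BMK}. In \S\ref{sec:comm}, we compute the commutator of a Chern class with a Hecke operator. Relations of this kind occur in the global geometric theory \cite{LW,Liu}, and such Chern classes were used for $\mathrm{GL}_n$ by Dat \cite{Dat}. The relation forces the parameter of a rigid representation to be rigid, and this yields the enhancements (\S\ref{sec:packets}). We then prove the multiplicity formulas for discrete series (\S\ref{sec:disc}) and for tempered representations (\S\ref{sec:temp}). Finally (\S\ref{sec:cons}), we list some consequences.

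\section{The theorems on multiplicities}\label{sec:thms}

Let $\G$ be a quasi-split connected reductive $k$-group with a fixed Whittaker datum. Let $W$ be the Weil group of $k$, and put $Z=Z(\wh\G)^W$. We identify $\overline{\Q}_\ell$ with $\C$ for some $\ell\ne p$. A basic element $b$ of the Kottwitz set $B(\G)$ defines an inner form $\G_b$ and a character $\kappa(b)$ of $Z$. The pure inner forms are those for which $\kappa(b)$ has finite order. We consider representations of all the groups $\G_b(k)$ together.

We write Langlands parameters in Weil--Deligne form, $\varphi=(r,N)$ with $r$ semisimple, and write $S_\varphi$ for the centralizer in $\wh\G$. A tempered parameter is determined up to conjugacy by $r$, since $N$ lies in the open orbit of the centralizer of $r$. All parameters called $\varphi$ are tempered.

If $\varphi$ is discrete, let $\Pi_\varphi$ be the set of irreducible tempered representations of the groups $\G_b(k)$, $b$ basic, whose Fargues--Scholze parameter is $r$. In general $\varphi$ comes from a discrete parameter $\varphi_M$ of a Levi subgroup $M$. We then let $\Pi_\varphi$ consist of the constituents of the representations of the groups $\G_b(k)$ that are parabolically induced from members of $\Pi_{\varphi_M}$.

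The first theorem supplies the enhancements. We write $\Irr(H,\alpha)$ for the set of irreducible algebraic projective representations of $H$ with cocycle $\alpha$.

\begin{thm}\label{thm:packets}
Let $\varphi$ be discrete. Then $\Pi_\varphi$ consists of discrete series, and it is canonically a disjoint union of subsets, called packets. For each packet $P$ there are a subgroup $Z\subset H\subset S_\varphi$, a $2$-cocycle $\alpha$ of $H/Z$, and a bijection $\pi\mapsto\sigma_\pi$ from $P$ to $\Irr(H,\alpha)$, with the following properties.
\begin{enumerate}[(a)]
\item If $\pi$ is a representation of $\G_b(k)$, then $Z$ acts on $\sigma_\pi$ by $\kappa(b)$.
\item The Hecke operator of $V\in\Rep(\wh\G)$, acting on the discrete series as in \S\ref{sec:window}, corresponds to tensoring with $V|_H$.
\item For each basic $b$, the sum $\sum\dim(\sigma_\pi)\Theta_\pi$ over the members of $P$ on $\G_b(k)$ is stable. Up to a scalar, it is the only stable combination of these characters.
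\end{enumerate}
\end{thm}

In \S\ref{sec:temp}, we divide $\Pi_\varphi$ into packets for every tempered $\varphi$. Each packet again comes with a subgroup $H\subset S_\varphi$, a cocycle $\alpha$, and an injection $\pi\mapsto\sigma_\pi$ into $\Irr(H,\alpha)$.

Now let $\lambda\colon\G_1\hookrightarrow\G_2$ be an inclusion of quasi-split groups with the same derived group. Let $\varphi_2$ be a parameter for $\G_2$, and put $\varphi_1={}^L\lambda\circ\varphi_2$. Fix a basic $b\in B(\G_1)$, so that $\G_{1,b}\subset\G_{2,b}$.

\begin{thm}\label{thm:recip}
Let $P_2\subset\Pi_{\varphi_2}$ be a packet. The restrictions to $\G_{1,b}(k)$ of its members on $\G_{2,b}(k)$ have all their constituents in one packet $P_1\subset\Pi_{\varphi_1}$. The enhancements can be normalized so that ${}^L\lambda(H_2)\subset H_1$, $\alpha_2$ is the pullback of $\alpha_1$, and
\[
\mm(\pi_2,\pi_1)=\dim\Hom_{H_2}(\sigma_{\pi_2},\sigma_{\pi_1})
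\]
for all members $\pi_i\in P_i$ on $\G_{i,b}(k)$.
\end{thm}

To pass to the full component groups, we need the following part of the local Langlands conjecture. We say that (L) holds for $\varphi$ if (L1) holds for $\varphi_M$, and (L2) holds for $\G$ and for the inner form $\G_b$ under consideration.
\begin{enumerate}
\item[(L1)] (For discrete $\varphi$.) The stable combinations of the characters of the members of $\Pi_\varphi$ on $\G(k)$ form a line. This line contains a combination $\sum n_\pi\Theta_\pi$ with $\sum n_\pi^2=|S_\varphi/Z|$. Exactly one of these members is generic, and for it $n_\pi=1$.
\item[(L2)] If $\tau\in\Pi_{\varphi_M}$ lives on a Levi subgroup of the inner form, then the group generated by the reflections in the roots along which the Plancherel measure of $\tau$ vanishes is the Weyl group of $S_\varphi^\circ$.
\end{enumerate}
Condition (L2) is empty for discrete $\varphi$. Put $S_\varphi^\natural=S_\varphi/(S_\varphi\cap\wh\G_\der)^\circ$. An irreducible representation of $S^\natural_\varphi$ on which $Z$ acts by a character of finite order is the same as an irreducible representation of $\pi_0(S_\varphi)$.

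\begin{thm}\label{thm:main}
Suppose that {\rm(L)} holds for one of $\varphi_1$, $\varphi_2$. Then it holds for the other. Moreover, for $i=1,2$, the map $\pi\mapsto\sigma_\pi$ is a bijection from the members of $\Pi_{\varphi_i}$ on $\G_{i,b}(k)$ to the irreducible representations of $S^\natural_{\varphi_i}$ lying over $\kappa(b)$. It is normalized by sending the generic member on $\G_i(k)$ to the trivial representation, and
\[
\mm(\pi_2,\pi_1)=\dim\Hom_{S_{\varphi_2}}(\sigma_{\pi_2},\sigma_{\pi_1}).
\]
\end{thm}

For pure inner forms, this is the formula of \cite[Conjecture 1]{AP}. Non-tempered parameters and non-injective $\lambda$ are treated in \S\ref{sec:cons}.

\section{Generalities on sheaves on $\Bun_\G$}\label{sec:bun}

We use $\overline{\Q}_\ell$-sheaves, with the six operations as in \cite{HHS}. For any $b\in B(\G)$, the functors $i_{b!}$ and $i_{b\sharp}$ take complexes of representations of $\G_b(k)$ to sheaves on $\Bun_\G$. The first is extension by zero, and the second is left adjoint to $i_b^*$. The sheaf $i_{b\sharp}\tau$ has stalk $\tau$ at $b$ and is supported on $\{b'\le b\}$. The two functors agree for basic $b$. We renormalize all three functors by the usual modulus character and shift.

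A sheaf is \emph{finite} if it has finitely many nonzero stalks, each a bounded complex with cohomology of finite length. We use the following facts.
\begin{enumerate}
\item[(F1)] \cite[\S IX.2]{FS} For $V\in\Rep({}^L\G)$, the Hecke operator $T_V$ takes finite sheaves to finite sheaves with a continuous action of $W$. Both $T_VT_{V'}$ and $T_{V'}T_V$ are identified, $W\times W$-equivariantly, with an operator $T_{V\boxtimes V'}$, which restricts to $T_{V\otimes V'}$ on the diagonal. Forgetting $W$ gives an action of $\Rep(\wh\G)$. We fix signs so that $T_V$ multiplies $\kappa$ by the character through which $Z$ acts on $V$.
\item[(F2)] \cite[\S\S IX.5--7]{FS} Finite sheaves decompose according to their semisimple parameters, and $T_V$ preserves this decomposition. Parameters are compatible with $i_{b!}$, with parabolic induction, with central characters and with twisting. Parameters and Hecke operators are compatible with homomorphisms that are isomorphisms on adjoint groups.
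\item[(F3)] \cite[Theorem 1.2.1 and \S2.2]{HHS}, \cite{HI} For a parabolic subgroup $Q$ with Levi subgroup $L$, the normalized functor $\Eis_Q=\Eis_{Q!}$ preserves finite sheaves, and these functors are transitive. Let $\beta\in B(L)$ be basic, with image $b\in B(\G)$, and let $I$ denote normalized induction from $L_\beta$ to $\G_b$ along the parabolic subgroup given by $Q$. Up to a shift, $\Eis_Q\,i_{\beta!}$ is $i_{b\sharp}I$ if the Newton point of $\beta$ is $Q$-dominant, and $i_{b!}I$ if it is $Q$-antidominant.
\end{enumerate}

Let $A_\G$ be the maximal split central torus. Fix a cocompact lattice $\Lambda\subset A_\G(k)$ and a unitary character $\chi$ of $\Lambda$. From now on, sheaves are $\chi$-twisted sheaves on the quotient of $\Bun_\G$, or of $\Bun_L$, by the action of $B\Lambda$. On a stratum, these are complexes of representations on which $\Lambda$ acts by $\chi$. The correspondences defining the functors above are $B\Lambda$-equivariant, so (F1)--(F3) remain true. With this convention, discrete series satisfy
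\begin{equation}\label{eq:ext}
\Ext^n(\pi,\pi')=0\quad\text{unless $n=0$ and $\pi\cong\pi'$}
\end{equation}
by \cite{Me}.

The next lemma is standard; for Borel subgroups see \cite{Ham}.

\begin{lem}\label{lem:filt}
The sheaf $T_V\Eis_QX$ is a finite iterated extension of shifts of the sheaves $\Eis_QT_{V_i}X$, where the $V_i$ are the isotypic parts of $V$ under $Z(\wh L)^\circ$.
\end{lem}

\begin{proof}
Fix the leg. By base change, $T_V\Eis_QX$ is computed on the stack of $Q$-bundles together with a modification of the associated $\G$-bundle. Stratify this stack by the components of the affine Grassmannian of $Q$. Finitely many strata meet the support of the Satake sheaf, and each is a part of the Hecke stack $\mathrm{Hck}_Q$. Recording the modified $Q$-bundle gives a map $\mathrm{Hck}_Q\to\mathrm{Hck}_L\times_{\Bun_L}\Bun_Q$, which is locally the map $\mathrm{Gr}_Q\to\mathrm{Gr}_L$. So the direct image of the Satake sheaf of $V$ is its constant term, which is a shift of the Satake sheaf of $V_i$ \cite[\S VI.7]{FS}. The modulus character that normalizes $\Eis_Q$ comes from $\Bun_{L/L_\der}$, so it commutes with $T_{V_i}$ when the leg is fixed.
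\end{proof}

\section{Reduction of Hecke operators to the discrete series}\label{sec:window}

Fix a semisimple parameter $r$, and let $\cF$ be the category of finite sheaves with parameter $r$. Fix a maximal split torus $A_0$, and a Weyl-invariant inner product on $\fa=X_*(A_0)\otimes\mathbf R$. All Levi subgroups contain $A_0$.

A \emph{datum} is a triple $d=(L,\beta,\tau)$, where $L$ is a Levi subgroup, $\beta\in B(L)$ is basic, and $\tau$ is an essentially discrete series of $L_\beta(k)$ whose parameter maps to $r$. It determines two vectors in $\fa_L$: the Newton point $\nu$ of $\beta$, and the real part $\xi$ of the central character of $\tau$. Since $\chi$ is unitary, $\xi$ is orthogonal to $\fa_\G$. By (F2), $\xi$ takes only finitely many values. We order data lexicographically by $(|\nu|,|\xi|)$. There is no infinite descending chain.

For a parabolic subgroup $Q$ with Levi subgroup $L$, put $E_Q(d)=\Eis_Q\,i_{\beta!}\tau$. Let $b$ be the image of $\beta$ in $B(\G)$. Let $I(d)$ be the representation of $\G_b(k)$ induced from $\tau$ along a parabolic subgroup for which $\xi$ is dominant. It is a direct sum of standard modules, and every standard module with parameter $r$ is a summand of some $I(d)$. Define
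\[
S(d)=i_{b\sharp}I(d)\ \text{ if }(\nu,\xi)\ge0,\qquad S(d)=i_{b!}I(d)\ \text{ if }(\nu,\xi)<0 .
\]
Let $\epsilon$ be $1$ in the first case and $-1$ in the second. By (F3), up to a shift,
\begin{equation}\label{eq:std}
S(d)\cong E_Q(d)\quad\text{if the closed chamber of $Q$ contains $\epsilon\nu+t\xi$ for small $t>0$.}
\end{equation}
By the Langlands classification and induction on $b$, a sheaf in $\cF$ supported on a quasi-compact open set lies in the thick subcategory generated by the $S(d)$ with $b$ in that set.

Let $\cK\subset\cF$ be the thick subcategory generated by the $S(d)$ with $\xi\ne0$. Call $E_Q(d)$ \emph{positive} if $(z,\xi)>0$ for some $z$ in the closed chamber of $Q$. By \eqref{eq:std}, the generators of $\cK$ are positive.

\begin{prop}\label{prop:stable}
Every positive $E_Q(d)$ lies in $\cK$. The category $\cK$ is stable under Hecke operators.
\end{prop}

\begin{proof}
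We prove the first assertion by induction on $d$. Let $Q$ and $Q'$ be adjacent, and suppose that their common wall contains a vector $z$ with $(z,\xi)>0$. They generate a parabolic subgroup $Q_1$, with a Levi subgroup $L_1$ in which $L$ is maximal. By transitivity, $E_Q(d)=\Eis_{Q_1}X$ and $E_{Q'}(d)=\Eis_{Q_1}X'$, where $X$ and $X'$ are the two Eisenstein series of $\tau$ on $\Bun_{L_1}$. Let $b_1$ be the image of $\beta$ in $B(L_1)$. Up to shifts and interchanging $X$ with $X'$, there are three cases.
\begin{enumerate}[(i)]
\item If $b_1$ is not basic, then $X=i_{b_1\sharp}\tau$ and $X'=i_{b_1!}\tau$. The cone of the natural map $X\to X'$ is supported on $\{b'<b_1\}$, where $|\nu|$ is smaller.
\item If $b_1$ is basic and $\xi\in\fa_{L_1}$, then $X$ and $X'$ are isomorphic, being twists of unitary representations with the same character.
\item If $b_1$ is basic and $\xi\notin\fa_{L_1}$, the intertwining operator $X\to X'$ has the Langlands quotient as its image. All other constituents have Langlands exponents of smaller length \cite[XI.2.13]{BW}.
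\end{enumerate}
In each case there is a map $X\to X'$ whose cone is generated by sheaves $S(d')$ on $\Bun_{L_1}$ with $d'<d$. The center of $L_1$ acts throughout by the same character, so $(z,\xi(d'))=(z,\xi)>0$. Hence $\Eis_{Q_1}S(d')$ is positive, and it lies in $\cK$ by induction. So $E_Q(d)\in\cK$ if and only if $E_{Q'}(d)\in\cK$.

The half-space $\{z\in\fa_L:(z,\xi)>0\}$ is convex. Any two chambers that meet it are therefore joined by a segment inside it that crosses walls one at a time. The half-space contains $\epsilon\nu+t\xi$, so by \eqref{eq:std} one of these chambers gives $S(d)\in\cK$. This proves the first assertion.

Now let $E_Q(d)$ be positive, with $z$ as in the definition. The sheaves $T_{V_i}i_{\beta!}\tau$ of Lemma \ref{lem:filt} are finite and have the same central character as $\tau$. So they are generated by sheaves $S(d')$ on $\Bun_L$ with $(z,\xi(d'))=(z,\xi)$. Applying $\Eis_Q$ to these gives positive sheaves. Thus $T_VE_Q(d)\in\cK$.
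\end{proof}

Call $r$ \emph{isolated} if there is no datum with $L\ne\G$ and $\xi=0$. Let $\cC\subset\cF$ be generated by the $i_{b!}\pi$ with $b$ basic and $\pi$ a discrete series. By \eqref{eq:ext}, every object of $\cC$ is a direct sum of shifts of these.

\begin{cor}\label{cor:window}
If $r$ is isolated, then $\cC\to\cF/\cK$ is an equivalence. Hence Hecke operators act on $\cC$.
\end{cor}

\begin{proof}
The category $\cK$ is generated by three thick subcategories. The first, $\cK_\sharp$, is generated by the $i_{b\sharp}\tau$, with $b$ non-basic and $\tau$ irreducible with $(\nu,\xi)\ge0$. The second, $\cK_!$, is generated by the $i_{b!}\tau$, with $b$ non-basic and $(\nu,\xi)<0$. Here $(\nu,\xi)$ depends only on the central character of $\tau$. The third, $\cK_0$, is generated by the non-tempered standard modules on basic strata.

Together with $\cC$, these generate $\cF$. We claim that in the sequence
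\begin{equation}\label{eq:sod}
\cK_\sharp,\quad\cK_0,\quad\cC,\quad\cK_!
\end{equation}
there are no nonzero maps from a term to a later one. For $\cK_\sharp$, use the adjunction with $i_b^*$, and central characters. For $\cK_!$, use that basic strata are open. Finally, by second adjointness, $\Ext^*(I(d),\pi)=\Ext^*(\tau,\pi_{\overline Q})$, where $\pi_{\overline Q}$ is the Jacquet module for the opposite parabolic subgroup. This vanishes, since $\xi$ is nonzero and $Q$-dominant, while by Casselman's criterion the exponents of $\pi_{\overline Q}$ lie in the negative of the obtuse cone of $Q$.

So \eqref{eq:sod} is a semiorthogonal decomposition, and the quotient by the other three terms is $\cC$.
\end{proof}

The filtration given by \eqref{eq:sod} is functorial. Morphisms between finite sheaves carry the relatively discrete condensed structure \cite[\S IX.1]{FS}, so the filtration extends to objects with a continuous action of $W^n$. Thus (F1) holds on $\cC$.

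\section{A commutator relation}\label{sec:comm}

Legs of Hecke operators move in $\Div^1$. Local systems on $(\Div^1)^n$ are continuous representations of $W^n$, with the same cohomology \cite[\S\S IV.7, IX.1]{FS}. The space $\Div^1$ is proper and cohomologically smooth of dimension one, and its Poincar\'e duality is Tate's local duality.

Let $S$ be either $\Div^1$ or its geometric point $\Spd C$, and let $\Delta\subset S\times\Div^1$ be the graph of $S\to\Div^1$. Tate twists refer to the first factor. If $X$ and $X'$ are universally locally acyclic over $S\times\Div^1$, then $\Delta^!X'=\Delta^*X'(-1)[-2]$. This gives a map
\[
\Gys\colon\Hom(\Delta^*X,\Delta^*X')\longrightarrow\Hom(X,X'(1)[2]),
\]
natural in $X$ and $X'$.

Let $\fg$ be the Lie algebra of $\wh\G_\der$, and let $\Omega\in\fg\otimes\fg$ be the Casimir tensor of the Killing form.

\begin{prop}\label{prop:comm}
There is a canonical $W$-equivariant transformation $c\colon\one\to T_\fg(1)[2]$ with the following property. Let $c_V\colon T_V\to T_V(1)[2]$ be obtained from $c$ and the action $\fg\otimes V\to V$. Then, for all $V$ and $V'$,
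\begin{equation}\label{eq:comm}
c_VT_{V'}-T_{V'}c_V=\Gys(\Omega)
\end{equation}
as $W\times W$-equivariant transformations $T_{V\boxtimes V'}\to T_{V\boxtimes V'}(1)[2]$.
\end{prop}

\begin{proof}
We construct $c$ as a morphism of Satake sheaves $\cS_V$ on the local Hecke stack, and prove \eqref{eq:comm} there. This suffices: Hecke operators are given by proper correspondences, so they commute with tensoring by $\Delta_*\overline{\Q}_\ell$, and hence with $\Gys$. We may assume that $\G$ is adjoint. The general case follows by pullback, which also makes $c$ equivariant for $B\Lambda$.

\emph{Step 1.} Let $a\colon\cS_U\to\cS_{U'}(1)[2]$ be a morphism over $S$. Place $V'$ at a second leg. The sheaf $\cS_{U\boxtimes V'}$ is the convolution of $\cS_U$ and $\cS_{V'}$ in either order, so we get two morphisms $a*1$ and $1*a$. Away from $\Delta$, each is canonically the external product of $a$ with the identity. Their difference thus has a canonical lift to a class with support in $\Delta$. That is, it equals $\Gys(\omega_{V'})$ for a canonical $\wh\G$-map
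\[
\omega_{V'}\colon U\otimes V'\longrightarrow U'\otimes V'.
\]
This map is natural in $V'$. Moving $a$ first past $V'$ and then past $V''$ shows that $\omega_{V'\otimes V''}$ is the sum of $\omega_{V'}$ and $\omega_{V''}$, each acting in its own slots. By Tannakian duality, $\omega$ is the action of an element
\[
\theta(a)\in(\Hom(U,U')\otimes\fg)^{\wh\G}.
\]
The map $\theta$ commutes with base change in $S$. It also commutes with composing or tensoring $a$ with morphisms of the Satake category.

\emph{Step 2.} Let $S=\Spd C$. By \cite[Corollary VI.6.7]{FS}, morphisms between Satake sheaves can be computed on the Witt vector Grassmannian. There the Satake sheaves are parity sheaves, and
\begin{equation}\label{eq:dsat}
\Ext^*(\one,\cS_U)\cong(U\otimes\mathrm{Sym}(\fg[-2]))^{\wh\G}
\end{equation}
by \cite{Ban}.

Let $T$ be a maximal torus of $\G_C$, let $\mu$ be a regular dominant coweight, and let $V=V_\mu$. Choose a character $\eta$ of $T$ that is nontrivial on each simple factor. The open stratum of the support of $\cS_V$ has the cohomology of $BT$. By parity, the class $c_1(\eta)$ on this stratum extends to a morphism $a\colon\cS_V\to\cS_V(1)[2]$.

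Let $V'=V_{\mu'}$, and write $D_1$, $D_2$ for the two legs. Restrict to the section given by the modification of the trivial $T$-bundle by $\mu D_1+\mu'D_2$. Both convolution maps are isomorphisms over this section, and the stalk has rank one. On it, one of $a*1$, $1*a$ is the Chern class of the trivial line bundle on $D_1$. The other is the Chern class of $\cO(D_2)^{\pm\langle\eta,\mu'\rangle}|_{D_1}$.

The canonical section of $\cO(D_2)|_{D_1}$ vanishes exactly on $\Delta$. Locally it is the map $H^0(\cO(1))\to\mathbf A^1$ of the fundamental exact sequence, which is a $k$-torsor. So the class of this section with support in $\Delta$ is nonzero. Therefore $\omega_{V'}$ acts on $V_{\mu+\mu'}\subset V\otimes V'$ by a fixed nonzero multiple of $\langle\eta,\mu'\rangle$.

It follows that $\theta(a)$, viewed as a $\wh\G$-map $\fg^*\to\End V$, is nonzero on each simple factor, and so is injective. Transpose $a$ to a morphism $\one\to\cS_{\End V}(1)[2]$, and compose with the $\wh\G$-maps $\End V\to\fg$. We find that
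\[
\theta\colon\Ext^2(\one,\cS_\fg(1))\longrightarrow(\fg\otimes\fg)^{\wh\G}
\]
is surjective. By \eqref{eq:dsat}, it is bijective.

\emph{Step 3.} This bijection is $W$-equivariant, and $\Omega$ is invariant. Also $\Ext^n(\one,\cS_\fg)=0$ for $n<2$, by \eqref{eq:dsat}. So $\theta^{-1}(\Omega)$ descends uniquely along the $W$-torsor $\Spd C\to\Div^1$, to a class $c$. Then $\theta(c_V)$ is the image of $\Omega$ in $\End V\otimes\fg$, which is \eqref{eq:comm}.
\end{proof}

By the naturality of $\Gys$, both sides of \eqref{eq:comm} respect the filtration \eqref{eq:sod}. So, for isolated $r$, the relation holds on $\cC$.

\section{The packet of a discrete parameter}\label{sec:packets}

Suppose that $r$ is isolated. Say that two discrete series in $\cC$ are in the same \emph{packet} if one occurs in a Hecke translate of the other. This is an equivalence relation, because $T_V$ and $T_{V^*}$ are adjoint. Fix a packet $P$.

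On $P$, the functor $T_V$ is a matrix $M_V$, indexed by $P\times P$, of finite-dimensional complexes with an action of $W$. Composition is the matrix product. Let $\cE$ be the monoidal category of column-finite such matrices of graded vector spaces. We write $T_V$ also for the cohomology of $M_V$, viewed in $\cE$.

Let $\cE'$ be the category of objects $X\in\cE$ equipped with isomorphisms $XT_V\cong T_VX$, natural and multiplicative in $V\in\Rep(\wh\G)$. This is an abelian monoidal category with exact product. Evaluation on any one $\pi\in P$ is faithful, so its Hom spaces are finite-dimensional and its unit is simple. The functor $V\mapsto T_V$ is central. By \cite[Proposition 1]{Bez}, the subquotients of the $T_V$ in $\cE'$ form a category
\[
\cA\cong\Rep(H_0),
\]
for a closed subgroup $H_0\subset\wh\G$, with $T_V$ corresponding to $V|_{H_0}$.

The actions of $W$ on the $T_V$ are compatible with tensor products. They therefore come from a continuous $\ell$-adic parameter $\psi\colon W\to{}^L\G$ that centralizes $H_0$. By the definition of excursion operators, the semisimplification of $\psi$ is $r$.

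For $Y\in\cA$, put $\Phi(Y)=\bigoplus_n\Hom_\cE(\one,Y[n])$. This functor is exact, so it commutes with the cohomology of $W$. Thus
\[
\Ext^i_W(T_V,T_V[*])=\Phi(H^i(W,\End V)),
\]
and similarly for $W\times W$. Call an element of $\Phi(Y)$ \emph{central} if it is a morphism in $\cE'$, that is, if it commutes with every $T_{V'}$, with the usual signs.

\begin{lem}\label{lem:odd}
A central element of odd degree is zero.
\end{lem}

\begin{proof}
Otherwise an odd shift $\one[n]$ is a subquotient of some $T_V$ in $\cE'$. Then $\one[nm]$ is a subquotient of $T_{V^{\otimes m}}$ on which the symmetric group acts by the sign. So it is a subquotient of $T_{\Lambda^mV}$. This is impossible for $m>\dim V$.
\end{proof}

\begin{prop}\label{prop:surj}
The transformation $c$ induces an $H_0$-eigenvector $c_0\in H^0(W,\fg(1))$, possibly zero, and
\[
\ad c_0\colon H^i(W,\fg)\longrightarrow H^i(W,\fg(1))
\]
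is surjective for $i=0,1$.
\end{prop}

\begin{proof}
We first split $M_V$. Since $W$ has cohomological dimension two, the only obstruction to $M_V$ being the sum of its cohomology groups is a class of degree $-1$ in $\Phi(H^2(W,\End V))$. The isomorphism $M_VM_{V'}\cong M_{V'}M_V$ is equivariant for the first copy of $W$, so this class is central. By Lemma \ref{lem:odd}, it vanishes.

Choose splittings, and write $c_V=c_0+c_1+c_2$, where $c_i\in\Phi(H^i(W,\End V(1)))$ has degree $2-i$. The isomorphism $M_VM_{V'}\cong M_{V'}M_V$ takes the form $1+\beta_1+\beta_2+\cdots$, where $\beta_i$ involves $H^i(W\times W,\cdot)$ and has degree $-i$. By naturality, $\Gys(\Omega)$ involves only $H^2(W\times W,\cdot)$. We compare terms in \eqref{eq:comm}.

The terms in $H^0$ show that $c_0$ is central. The same then holds for the map $\one[-2]\to T_\fg$ from which it comes. If this map is nonzero, then $\one[-2]$ is a character $u$ of $H_0$, and the map is a $u$-eigenvector in $H^0(W,\fg(1))$. We call this vector $c_0$ too. Taking the commutator with $c_0$ is then the map $\Phi(\ad c_0)$.

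The terms in $H^1$ give
\[
c_1T_{V'}-T_{V'}c_1+[\beta_1,c_0]=0.
\]
So the image of $c_1$ in $\Phi$ of the cokernel of $\ad c_0$ on $H^1(W,\End V(1))$ is central. Its degree is odd, so it is zero. Since $\Phi$ is exact, $c_1=[\gamma,c_0]$ for some $\gamma$ of degree $-1$ in $\Phi(H^1(W,\End V))$. After changing the splitting of $M_V$ by $1\pm\gamma$, we have $c_1=0$.

The terms in $H^2$ now give
\[
c_2T_{V'}-T_{V'}c_2+[\beta_2,c_0]=\Gys(\Omega).
\]
The first two terms have K\"unneth type $(2,0)$. So, for $i=0,1$, the component of $\Gys(\Omega)$ of type $(i,2-i)$ vanishes modulo the image of $\ad c_0$ in the first factor. This holds at first after applying $\Phi$. It then holds in $\cA$, because the component is central and $\cE'\to\cE$ is faithful.

Take $V=V'=\fg$, and note that $\fg$ is a direct summand of $\End\fg$. The component in question is then the tensor in $H^i(W,\fg(1))\otimes H^{2-i}(W,\fg)$ given by the class of the diagonal. By Poincar\'e duality it is nondegenerate. Hence $\ad c_0$ is surjective.
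\end{proof}

\begin{lem}\label{lem:lie}
The centralizer of $(\psi,c_0)$ in $\fg$ is zero, and there is a discrete parameter of the form $(r,e)$. Given a finite group $\Gamma$ of automorphisms of $\fg$ that commutes with $\psi$ and fixes $c_0$, one can take $e$ to be fixed by $\Gamma$.
\end{lem}

\begin{proof}
By duality, $H^1(W,\fg)$ and $H^1(W,\fg(1))$ have the same dimension, so $\ad c_0$ is injective on $H^1$. It preserves unramified classes, and these form a space of the same dimension as $H^0$. Thus $\dim H^0(W,\fg)\le\dim H^0(W,\fg(1))$. So the surjection $\ad c_0$ on $H^0$ is bijective, which is the first assertion.

The logarithm of the unipotent part of Frobenius centralizes $(\psi,c_0)$, so it vanishes. Thus $\psi$ corresponds to a pair $(r,N)$. Let $\fg_j$ be the space of $r(W)$-invariants in $\fg(-j)$, so that $N\in\fg_1$. Then $H^0(W,\fg)$ is the kernel of $\ad N\colon\fg_0\to\fg_1$, and $H^0(W,\fg(1))$ is dual to its cokernel. These are isomorphic as $\Gamma$-modules, so
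\[
\dim\fg_0^\Gamma=\dim\fg_1^\Gamma.
\]
In particular, $\dim\fg_0=\dim\fg_1$.

The graded Lie algebra $\bigoplus\fg_j^\Gamma$ is reductive. Its degree zero group has finitely many orbits in degree one, so there is $e\in\fg_1^\Gamma$ for which $\ad e\colon\fg_0^\Gamma\to\fg_1^\Gamma$ is surjective, hence bijective. Complete $e$ to an $\mathfrak{sl}_2$-triple with neutral element $h\in\fg_0^\Gamma$.

The grading of $\bigoplus\fg_j$ is given by a unique element $\rho$ of its derived algebra, and $\rho\in\fg_0^\Gamma$. Since $2\rho-h$ commutes with $e$, we have $h=2\rho$. By the representation theory of $\mathfrak{sl}_2$, the map $\ad e\colon\fg_0\to\fg_1$ is surjective, hence injective. So $(r,e)$ is discrete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:packets}]
\emph{The parameter is isolated.} Let $\varphi=(r,N)$ be discrete, and suppose that there is a datum with $\xi=0$. Choose one with $L$ minimal. The parameter of its representation $\tau$ is then isolated for $L$. By Lemma \ref{lem:lie}, applied to $L$, it underlies a discrete parameter of $L$. This parameter is tempered, since $\xi=0$. So it is conjugate to $\varphi$, and hence $L=\G$. Thus $r$ is isolated, and $\Pi_\varphi$ is the set of discrete series in $\cC$.

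\emph{The group $H$.} Fix a packet $P$. Let $\cM$ be the semisimple category with simple objects $P$ obtained from $\cC$ by forgetting degrees. By (F1), $P$ has a member $\pi$ on $\G(k)$. Put
\[
A=\bigoplus_{V\in\Irr(\wh\G)}\Hom^*_\cC(\pi,T_V\pi)\otimes V^*.
\]
This is a $\wh\G$-algebra on which $Z$ acts trivially. As in \cite{Os}, $\cM$ is the category of finitely generated equivariant $A$-modules.

Let $H'\subset H_0$ be the stabilizer of $c_0$. It is the kernel of $u$ if $c_0\ne0$. The central morphisms $\one[2n]\to T_V$ therefore provide a central subalgebra $\cO(\wh\G/H')$ of $A$. So $H'$ contains $Z$, and $A$ is induced from an $H'$-algebra $B$. By Lemma \ref{lem:lie}, the group $H'/Z$ is finite, so $B$ has finite dimension. Since $\cM$ is semisimple and indecomposable, $B$ is semisimple and $H'$ permutes its simple factors transitively.

Let $H$ be the stabilizer of one factor. Then $A$ is an Azumaya algebra over
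\[
Y=\mathrm{Spec}\,Z(A)=\wh\G/H.
\]
Taking the fibre at the base point identifies $\cM$ with $\Rep(H,\alpha)$, where $\alpha$ is the cocycle of the action of $H/Z$ on that factor. Lemma \ref{lem:lie} gives an $H$-fixed $e$, and $(r,e)$ is conjugate to $\varphi$. So $H\subset S_\varphi$ after conjugation. This proves (a) and (b).

\emph{Stability.} Fix a basic $b$, and let $V$ be trivial on $Z$. For members $\pi,\pi'$ of $P$ on $\G_b(k)$, let $N_V(\pi',\pi)$ be the total dimension of $M_V(\pi',\pi)$, and let $E_V(\pi',\pi)$ be its Euler characteristic.

Let $g\in\G_b(k)$ be strongly regular and elliptic, with centralizer $T_g$. For a weight $\mu\in X_*(T_g)$ of $V$, let $g_\mu$ be the stable conjugate of $g$ whose invariant is the image of $\mu$ in $H^1(k,T_g)$. By \cite[Proposition 6.4.5 and Theorem 6.5.2]{HKW}, the character of $i_b^*T_Vi_{b!}\pi$ at $g$ is $\sum_\mu\dim V[\mu]\,\Theta_\pi(g_\mu)$, up to replacing $\mu$ by $-\mu$. We claim that
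\begin{equation}\label{eq:hkw}
\sum_{\pi'}E_V(\pi',\pi)\,\Theta_{\pi'}(g)=\sum_\mu\dim V[\mu]\,\Theta_\pi(g_\mu).
\end{equation}

We must check that the stalks at $b$ of objects of $\cK$ have characters vanishing on elliptic elements. The Euler--Poincar\'e pairing is the elliptic pairing of characters \cite{SS}. Since $r$ is isolated, it suffices to show that these stalks pair to zero with every discrete series $\pi'$. This is clear for $\cK_0$ and $\cK_!$. For a generator $i_{b'\sharp}\tau$ of $\cK_\sharp$, choose a surjection $\G_{b'}(k)/\Lambda\to\ZZ$. Then $\tau$ is the cone of $t-1$ acting on the finitely generated representation $\tau[t^{\pm1}]$. The stalks of $i_{b'\sharp}\tau[t^{\pm1}]$ are compact, so their $\Ext$ groups with $\pi'$ are finite-dimensional. The Euler characteristic of the cone is therefore zero. This proves \eqref{eq:hkw}.

The constant term of the local character expansion of $\Theta_\pi$ is a fixed nonzero multiple of the formal degree $f(\pi)$ \cite{Ro}. Comparing terms of homogeneity zero in \eqref{eq:hkw} gives $fE_V=(\dim V)f$. The vector $x(\pi)=\dim\sigma_\pi$ satisfies $N_Vx=(\dim V)x$, by (b). So $fE_Vx=fN_Vx$. Since $f$ and $x$ are positive and $E_V\le N_V$ entrywise, we get $E_V=N_V$.

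Thus $\Theta=\sum x(\pi)\Theta_\pi$ satisfies
\[
\sum_\mu\dim V[\mu]\,\Theta(g_\mu)=\dim V\cdot\Theta(g).
\]
Take $V=\fg$. The coroots generate the finite group that indexes the conjugacy classes in the stable class of $g$. By the maximum principle, $\Theta$ is constant on that stable class. A combination of discrete series that is stable on the elliptic set is stable, by \cite[Theorem 6.1]{A3} and \cite[Ch.~XI]{MW}.

Conversely, by \eqref{eq:hkw}, a stable combination is an eigenvector of each $N_V$ with eigenvalue $\dim V$. By the Perron--Frobenius theorem, it is a multiple of $x$.
\end{proof}

\begin{cor}\label{cor:L1}
Condition {\rm(L1)} holds if and only if $\Pi_\varphi$ is a single packet, $H=S_\varphi$, and exactly one member on $\G(k)$ is generic, with $\dim\sigma_\pi=1$. In that case $\alpha$ is trivial.
\end{cor}

\begin{proof}
Assume (L1). Every packet gives a stable combination on $\G(k)$, so there is only one packet. Then $\dim\sigma_\pi=a\,n_\pi$, where $a\ge1$ is the dimension attached to the generic member. Hence $a^2|S_\varphi/Z|=|H/Z|$, which forces $a=1$ and $H=S_\varphi$. The converse follows from Theorem \ref{thm:packets}(c).
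\end{proof}

\begin{rem}\label{rem:equiv}
The category of all finitely generated $A$-modules is the de-equivariantization of $\cM$. It and its center $\cO(Y)$ are intrinsic to the module category $\cM$. So is the equivariant map from $Y$ to the space of pairs $(\psi,c_0)$. Hence symmetries of $\cM$ act on all of these.

Suppose that a group $\Gamma$ acts on $A$-modules, compatibly with a transitive action on $Y$. The stabilizer $\Gamma_y$ acts on the fibre category at $y$, which is the category of vector spaces. This action defines a cocycle $\alpha$, and the $\Gamma$-equivariant modules are the objects of $\Rep(\Gamma_y,\alpha)$. Passing to a transitive subgroup of $\Gamma$ restricts both the cocycle and the representation.
\end{rem}

\section{Restriction of discrete series}\label{sec:disc}

We now prove Theorems \ref{thm:recip} and \ref{thm:main} for discrete parameters. Note that $\varphi_1$ is discrete if and only if $\varphi_2$ is. Put $D=\G_2/\G_1$, so that $\wh\G_1=\wh\G_2/\wh D$. Choose $\Lambda_2$ so that $\Lambda_1=\Lambda_2\cap\G_1(k)$ is cocompact in $A_{\G_1}(k)$. Let $X$ be the character group of the compact group $D(k)/\Lambda_2$.

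\begin{proof}[Proof of Theorem \ref{thm:recip} for discrete parameters]
The stack $\Bun_{\G_1}$ is the fibre of $\Bun_{\G_2}\to\Bun_D$ over the trivial bundle. Modulo the lattices, $\lambda\colon\Bun_{\G_1}\to\Bun_{\G_2}$ is thus a $D(k)/\Lambda_2$-torsor over an open and closed substack. Pullback along $\lambda$ is restriction of representations on each stratum. It commutes with $T_V$ for $V\in\Rep({}^L\G_1)$. By base change, it takes each $S(d)$ to a sum of such sheaves with the same $\xi$. So it preserves $\cK$, and it is a functor of module categories on the discrete series.

Let $\cM_2^0\subset\cM_2$ be the part of the category of $P_2$ that lies over the trivial $D$-bundle. Let $X_P\subset X$ be the group of $\omega$ with $P_2\otimes\omega=P_2$. It is finite, since such an $\omega$ fixes $\varphi_2$. For $x,y\in\cM_2^0$, descent along the torsor gives
\[
\Hom(\lambda^*x,\lambda^*y)=\bigoplus_{\omega\in X_P}\Hom(x,y\otimes\omega).
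\]
So the summands of the objects $\lambda^*x$ form the category $\cM_1$ of $X_P$-equivariant objects of $\cM_2^0$. The functor that forgets the equivariant structure is adjoint to $\lambda^*$. This description respects the action of $\Rep(\wh\G_1)$, since the corresponding Hecke correspondences lie over $\Bun_D$.

We have $H_2\cap\wh D=\wh D^W$, and this group acts trivially on $A_2$. So the $\wh\G_1$-algebra attached to $\cM_2^0$ is $A_2^{\wh D}$, an Azumaya algebra over $Y'=Y_2/\wh D$.

We claim that $X_P$ acts freely on $Y'$. Let $\omega\in X_P$ correspond to the cocycle $a_\omega\colon W\to\wh D$. Twisting by $\omega$ commutes with the action of $\Rep(\wh\G_2)$, and changes the action of $W$ on $T_V$ by $a_\omega$. This follows from the projection formula and the case of the torus $D$ \cite[\S IX.6]{FS}. So the action of $\omega$ on $Y'$ lifts to an automorphism of $Y_2$ that multiplies $\psi$ by $a_\omega$. If $\omega$ fixes a point of $Y'$, this automorphism moves a point of $Y_2$ by an element of $\wh D$. Then $a_\omega$ is the coboundary of that element, so $\omega=1$.

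Apply Remark \ref{rem:equiv} to the group $\wh\G_1\times X_P$ acting on $Y'$. By the claim, the stabilizer of the base point projects isomorphically onto a subgroup $H_1\subset\wh\G_1$. There is an exact sequence
\begin{equation}\label{eq:exact}
1\longrightarrow H_2/\wh D^W\longrightarrow H_1\longrightarrow X_P\longrightarrow1,
\end{equation}
and $\cM_1=\Rep(H_1,\alpha_1)$ as a module category. This category is indecomposable, so it is the category of a single packet $P_1$, whose group is $H_1$. The forgetful functor $\cM_1\to\cM_2^0$ is restriction to $H_2$. By adjunction,
\[
\mm(\pi_2,\pi_1)=\dim\Hom_{H_2}(\sigma_{\pi_2},\sigma_{\pi_1}).
\]
Finally, choose the element $e$ of Lemma \ref{lem:lie} to be fixed by $H_1$. It is then fixed by $H_2$, so $H_i\subset S_{\varphi_i}$ for both $i$.
\end{proof}

The proof also shows that, up to inversion, the map $H_1\to X_P$ is the restriction of the connecting map in the exact sequence
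\begin{equation}\label{eq:conn}
1\longrightarrow S_{\varphi_2}/\wh D^W\longrightarrow S_{\varphi_1}\longrightarrow H^1(W,\wh D).
\end{equation}
The image of this connecting map is the group $X_\varphi$ of characters $\omega$ with $\varphi_2\otimes\omega\cong\varphi_2$. By Clifford theory, the packets of $\G_2$ that restrict to $P_1$ are exactly the twists of $P_2$.

\begin{proof}[Proof of Theorem \ref{thm:main} for discrete parameters]
We use the criterion of Corollary \ref{cor:L1}. Every member of $\Pi_{\varphi_1}$ occurs in a discrete series of the corresponding form of $\G_2$. By (F2), a twist of that discrete series lies in $\Pi_{\varphi_2}$. Also, by uniqueness of Whittaker models, a generic $\pi_2$ has exactly one generic constituent, which has multiplicity one. A non-generic $\pi_2$ has none.

Suppose that (L1) holds for $\varphi_2$. Then $\Pi_{\varphi_1}=P_1$ and $X_P=X_\varphi$. Comparing \eqref{eq:exact} with \eqref{eq:conn} gives $H_1=S_{\varphi_1}$. There is exactly one generic $\pi_1$. It occurs only in the generic member $\pi_2$ of $P_2$, and occurs there once. By Theorem \ref{thm:recip}, $\sigma_{\pi_1}$ restricts to $\sigma_{\pi_2}$, so it has dimension one.

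Suppose that (L1) holds for $\varphi_1$. Then $\Pi_{\varphi_2}$ is nonempty, and each of its packets $P_2$ restricts to $P_1=\Pi_{\varphi_1}$. Comparing the two sequences gives $H_2=S_{\varphi_2}$ and $X_P=X_\varphi$. Any other packet in $\Pi_{\varphi_2}$ is a twist of $P_2$ by an element of $X_\varphi$, so it equals $P_2$. The generic members of $P_2$ are those that contain the generic $\pi_1$. Since $\sigma_{\pi_1}$ has dimension one, there is exactly one such member, and its enhancement is $\sigma_{\pi_1}|_{H_2}$.

In both cases, twist all enhancements by the inverse of $\sigma_{\pi_1}$, for the generic $\pi_1$. This trivializes both cocycles and gives the stated normalization. The formula is that of Theorem \ref{thm:recip}.
\end{proof}

\section{Restriction of tempered representations}\label{sec:temp}

Let $Q$ be a standard parabolic subgroup of $\G$ with Levi subgroup $M$, and put $W(M)=N_\G(M)(k)/M(k)$. Let $P\subset\Pi_{\varphi_M}$ be a packet, with group $H_M$. Put $C=(Z(\wh M)^W\cap\wh\G_\der)^\circ$. A basic $\beta\in B(M)$ has basic image $b\in B(\G)$ exactly when $\kappa(\beta)$ is trivial on $C$. Then $M_\beta$ is a Levi subgroup of $\G_b$, and $\beta$ is determined by $b$. We consider only such $\beta$.

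For $\tau\in P$, let $\Sigma_\tau$ be the set of reduced roots of $Q$ along which the Plancherel measure of $\tau$ vanishes. Fix one such set $\Sigma$. The \emph{packet} attached to $(P,\Sigma)$ consists of the constituents of the induced representations $I(\tau)$, for $\tau\in P$ with $\Sigma_\tau=\Sigma$. Let $R\subset W(M)$ be the stabilizer of $P$ and $\Sigma$. The stabilizer of such a $\tau$ in $R$ is its Knapp--Stein $R$-group.

Let $M_\beta^R$ be the preimage of $R$ in the normalizer of $M_\beta$ in $\G_b(k)$. Normalize intertwining operators by factors that depend only on the Plancherel measures, as in Langlands's construction \cite[\S4]{A1}. If $\tilde\tau$ is a representation of $M_\beta^R$ lying over such representations $\tau$, the normalized operators define an action of $R$ on $I(\tilde\tau)$. By the theory of the $R$-group \cite[\S2]{A2}, the functor
\begin{equation}\label{eq:ks}
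\tilde\tau\longmapsto I(\tilde\tau)^R
\end{equation}
is fully faithful, and it takes the irreducible $\tilde\tau$ bijectively to the members of the packet on $\G_b(k)$.

The group $W(M)$ acts on $\Bun_M$. The $R$-equivariant objects on the stratum of $\beta$ are the representations of $M^R_\beta$. By the functoriality of the Satake equivalence, the action on $\Bun_M$ is compatible with Hecke operators, with $W(M)$ acting on $\wh M$ by pinned automorphisms.

The Tits lifts of the elements of $W(M)$ lie in $\wh\G^W$ and induce these automorphisms. Their cocycle is the value at $-1$ of a sum of coroots of $\wh\G$, taken over a set stable under $W$ and under the Weyl group of $\wh M$. So it lies in $C$. Thus the group $\wh N$ generated by $\wh M$ and the lifts of $R$ satisfies $\wh N/C=(\wh M/C)\rtimes R$.

By Remark \ref{rem:equiv}, the $R$-equivariant objects in the part of $\cM$ under consideration form the category $\Rep(H/C,\alpha)$. Here $H\subset\wh N$ is the stabilizer of the base point of $Y$, and $H/H_M=R$. The group $H$ fixes $(\psi,c_0)$, and it acts on the Lie algebra of $\wh M_\der$ through a finite group. So $H\subset S_\varphi$ after conjugation, by Lemma \ref{lem:lie}. If $\pi=I(\tilde\tau)^R$, we define $\sigma_\pi$ to be the projective representation of $H$ that corresponds to $\tilde\tau$. By adjunction,
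\begin{equation}\label{eq:indmult}
\dim\Hom_{\G_b(k)}(\pi,I(\tau))=\dim\Hom_{H_M}(\sigma_\tau,\sigma_\pi).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:recip}]
Let the given packet of $\G_2$ be attached to $(P_2,\Sigma)$, where $P_2$ now denotes a packet of $M_2$. Put $M_1=M_2\cap\G_1$, and let $P_1$ be the packet of $M_1$ obtained in \S\ref{sec:disc}. Intertwining operators are given by the same integrals for the two groups. So Plancherel measures, normalizing factors and the set $\Sigma$ are unchanged by restriction, and by twisting by characters of $D(k)$.

We have $R_2\subset R_1$, and $R_1$ permutes the twists of $P_2$. For $M_2$ we use the lattice generated by $W(M)$-stable lattices for $M_1$ and $\G_2$. Its character is fixed by $R_1$.

Let $\pi_i=I(\tilde\tau_i)^{R_i}$. Let $\tau_2'$ be the representation of $M_{2,\beta}^{R_1}$ induced from $\tilde\tau_2$. Then $\pi_2=I(\tau_2')^{R_1}$, and this expression commutes with restriction to $\G_1$. By the full faithfulness of \eqref{eq:ks} for $\G_1$, the constituents of $\pi_2$ lie in the packet attached to $(P_1,\Sigma)$. Moreover, $\mm(\pi_2,\pi_1)$ is the multiplicity of $\tilde\tau_1$ in the restriction of $\tau_2'$.

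The adjunction of \S\ref{sec:disc} comes from the map $\Bun_{M_1}\to\Bun_{M_2}$, which is $R_1$-equivariant. So this multiplicity is that of $\tilde\tau_2$ in the $R_2$-equivariant object obtained from $\tilde\tau_1$ by the forgetful functor $\cM_1\to\cM_2^0$. That functor is pullback along $Y_2\to Y_1$, which is equivariant for $\wh N_2\to\wh N_1$. On fibres at the base points, it is restriction along $H_2\to H_1$. This gives the formula. As before, we choose $e$ to be fixed by $H_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \S\ref{sec:disc}, condition (L1) holds for $\varphi_{M_1}$ if and only if it holds for $\varphi_{M_2}$. The groups $S^\circ_{\varphi_1}$ and $S^\circ_{\varphi_2}$ have the same Weyl group, and restriction preserves Plancherel measures. So (L2) also passes from either group to the other.

Assume (L) for a parameter $\varphi$ of $\G$. Then $P=\Pi_{\varphi_M}$ and $H_M=S_{\varphi_M}$. By (L2), all the relevant $\tau$ have the same set $\Sigma$, which defines a Borel subgroup of $S_\varphi^\circ$ containing the maximal torus $(Z(\wh M)^W)^\circ$. The stabilizer of $P$ in $W(M)$ is the stabilizer of $\varphi_M$. So $H$ is the normalizer in $S_\varphi$ of this torus and this Borel subgroup. Hence $H/C=S_\varphi^\natural$.

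Let $\tau\in P$ be the generic member on $M(k)$. Then $I(\tau)$ has exactly one generic constituent $\pi$, which has multiplicity one, and no other $I(\tau')$ has a generic constituent. Since $I(w\tau)\cong I(\tau)$, the group $R$ fixes $\tau$. So $\sigma_\pi|_{H_M}$ is a multiple of $\sigma_\tau$, and \eqref{eq:indmult} shows that $\dim\sigma_\pi=1$. Twisting by its inverse trivializes $\alpha$ and gives the required bijection.

The generic member for $\G_1$ occurs in the generic member for $\G_2$. So, by Theorem \ref{thm:recip}, these twists are compatible for the two groups, and the formula follows from that theorem.
\end{proof}

\section{Consequences of the theorems}\label{sec:cons}

Restriction commutes with the formation of Langlands quotients, and the component group of a parameter is that of the tempered parameter of a Levi subgroup from which it arises \cite[\S4]{AP}. So Theorems \ref{thm:recip} and \ref{thm:main}, applied to Levi subgroups, give the same formulas for the Langlands quotients attached to the sets $\Pi_\varphi$. In particular, if (L) holds for $\G_2$ and $S^\natural_{\varphi_1}$ is abelian, then all multiplicities are at most one.

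For discrete parameters of quasi-split unitary and special orthogonal groups, (L1) follows from the endoscopic classification \cite{A4,Mok}, with its usual proviso about the twisted weighted fundamental lemma, and from its compatibility with the Fargues--Scholze construction \cite{DHKZ}. Theorem \ref{thm:main} then parametrizes the discrete series, and computes their restrictions, for every quasi-split group having the same derived group as one of these.

\begin{rem}
Adler and Prasad allow $\lambda$ to be any homomorphism that is a central isogeny on derived groups. Embed the kernel of $\G_1\times Z(\G_2)^\circ\to\G_2$ in an induced torus $K$, and push out. Then $\lambda$ factors as an inclusion $\G_1\subset\G_3$ with the same derived group, followed by a surjection $\G_3\to\G_2$ with kernel $K$.

The surjection is onto on the $k$-points of all the inner forms, so pullback along it is inflation. By (F2), inflation identifies $\Pi_{\varphi_2}$ with $\Pi_{\varphi_3}$ on each inner form, and it commutes with the operators $T_V$ for $V$ trivial on $Z_3$. Hence the algebra $A_3$ is induced from $A_2$ along $\wh\G_2/Z_2\subset\wh\G_3/Z_3$. It follows that $H_3=H_2Z_3$, and that enhancements for $\G_3$ restrict to those for $\G_2$. Since $\wh K^W$ is connected, also $S_{\varphi_3}=S_{\varphi_2}Z_3$. These identifications, made for Levi subgroups, commute with $W(M)$. So Theorems \ref{thm:recip} and \ref{thm:main} hold for every such $\lambda$.
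\end{rem}

\end{document}
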